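\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ind}{\mathrm{ind}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\lcm}{\mathrm{lcm}}
\newcommand{\td}{\mathrm{td}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\la}{\lambda}

\begin{document}

\title{Chern numbers and the index over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all congruences that the index imposes on the Chern numbers of a smooth projective variety over a $p$-adic field, away from $p$ in every dimension and at all primes in small dimension. The answer is given by the cobordism classes of Severi--Brauer varieties. It follows that a power of a prime $\ell\neq p$ dividing the index of a rationally connected $n$-fold is at most $n+1$, and that the index of a K3 surface divides $12$.
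\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a field. By a \textit{variety} over $F$ we mean a non-empty smooth projective equidimensional $F$-scheme, not necessarily geometrically connected. Let $X$ be a variety of dimension $n$. Its \textit{index} $\ind(X)$ is the greatest common divisor of the degrees of its closed points. The Chern numbers of $X$, which together make up its class $[X]$ in the Lazard ring $\LL$, are degrees of zero-cycles, so they are multiples of $\ind(X)$. In particular, the Riemann--Roch theorem gives, for every coherent sheaf $E$,
\begin{equation}\label{eqTodd}
\ind(X)\ \Big|\ \chi(X,E)\prod_{\ell\ \mathrm{prime}}\ell^{\lfloor n/(\ell-1)\rfloor}.
\end{equation}
Products of generic Severi--Brauer varieties show that the factor in (\ref{eqTodd}) is optimal if $F$ is unrestricted. Over a particular field there can be stronger relations between $[X]$ and $\ind(X)$, and the problem is to find all of them. Esnault, Levine and Wittenberg \cite{ELW} treated the following case:

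\begin{thm}\label{thmELW}
Suppose $F$ is complete for a discrete valuation, with algebraically closed residue field of characteristic $p\geq 0$. Let $m$ be the prime-to-$p$ part of $\ind(X)$, so $m=\ind(X)$ if $p=0$. Then $m$ divides $\chi(X,E)$ for every coherent sheaf $E$, and $[X]\in m\LL$.
\end{thm}

Over a $p$-adic field $K$ this is false, even for conics. The curves whose index does not divide $\chi(X,\cO_X)$ are the deficient curves of Poonen and Stoll \cite{PS}. For curves the situation is understood: the index divides $2g-2$, and by the work of Clark \cite{Clark} and Sharif \cite{Sharif} there is no other relation with the genus $g$. In higher dimension, Wittenberg \cite{Wi} proved an analogue of Theorem \ref{thmELW} over $K$, but it concerns the norm groups of the closed points rather than their degrees. Creutz and Viray \cite{CV} showed that a quartic del Pezzo surface over $K$ has a quadratic point, although (\ref{eqTodd}) allows index $4$. We know of no earlier improvement of (\ref{eqTodd}) for general varieties over $K$.

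There is a simple source of examples. Let $j$ be a divisor of $m$. Choose an extension $L/K$ of degree $m/j$ and a central division algebra of degree $j$ over $L$. Its Severi--Brauer variety, viewed over $K$, has index $m$ and class $\frac{m}{j}[\p^{j-1}]$.

In this paper we prove that these examples account for everything. If $p\nmid m$, then the classes of the $K$-varieties with index divisible by $m$ generate exactly the ideal
$$
J_m=\Bigl(\,\tfrac{m}{j}[\p^{j-1}]\ :\ j\mid m\,\Bigr)\subset \LL .
$$
The same holds for every $m$ in dimension $n\leq \max(2,2p-3)$; see Theorem \ref{thmMain}. In higher dimension we obtain the $p$-primary part only for varieties with a suitable regular model. Subject to this restriction at $p$, the factor in (\ref{eqTodd}) can be replaced by $\lcm(1,2,\dots,n+1)$, which is optimal. This bounds the index of rationally connected varieties, and shows that no K3 surface over a $p$-adic field has index $8$ or $24$. We also give an application to actions of finite abelian groups on complex varieties. The proof rests on a formula for $[X]$ in terms of the special fibre of a regular model and the logarithm of the universal formal group law.

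\section{Notation and terminology}

\subsection{Notation} A \textit{$p$-adic field} is a finite extension of $\Q_p$. For a complete discretely valued field $K$, we write $\cO$ for its ring of integers and $k$ for its residue field. We always assume that $K$ has characteristic $0$, and that $k$ is finite or has characteristic $0$.

If $A$ is a subgroup of a $\Q$-vector space and $\ell$ is a prime, put $A_{(\ell)}=A\otimes\Z_{(\ell)}$. Then $A=\bigcap_\ell A_{(\ell)}$. We will often use that $\ind(X)$ divides $\ind(Z)$ whenever there is a morphism $Z\to X$.

\subsection{Cobordism classes}\label{ssCob} Let $\Z[\mathbf{b}]=\Z[b_1,b_2,\dots]$, with $b_i$ of degree $i$. Put
$$
\exp(x)=x+b_1x^2+b_2x^3+\cdots,
$$
and let $\log(y)\in\Z[\mathbf{b}][[y]]$ be its inverse under composition. The \textit{Lazard ring} $\LL=\bigoplus_n\LL_n$ is the subring of $\Z[\mathbf{b}]$ generated by the coefficients of the formal group law $\exp(\log u+\log v)$. It is a polynomial ring over $\Z$, and $\LL\otimes\Q=\Q[\mathbf{b}]$; see \cite[A2.1]{Rav}.

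Let $P$ be the multiplicative characteristic class of virtual vector bundles whose value on a line bundle with first Chern class $x$ is $\exp(x)/x$. The \textit{class} of a variety $X$ over $F$ is
$$
[X]=\deg_F P(-T_X)\in\Z[\mathbf{b}].
$$
Its coefficients are Chern numbers, so
\begin{equation}\label{eqTriv}
[X]\in \ind(X)\cdot\Z[\mathbf{b}].
\end{equation}
The class is additive, multiplicative, and unchanged by extension of the ground field. Over any field, the classes of varieties generate the group $\LL$; see \cite[Thm. 8.2]{Mer}. The Todd genus is a ring homomorphism $\td:\LL\to\Z$ with $\td[X]=\chi(X,\cO_X)$. We extend it to $\LL\otimes\Q$.

For a variety $D$ over $F$, a line bundle $N$ on $D$, and $r\geq 0$, put
$$
\langle D,N,r\rangle=\deg_F\bigl(\exp(c_1(N))^r\cdot P(-T_D)\bigr)\in\Z[\mathbf{b}].
$$
This equals $[D]$ if $r=0$, and vanishes if $r>\dim D$.

\begin{defn}
Let $A$ be an $\LL$-submodule of $\LL\otimes\Q$. A field $F$ is \textit{of type $A$} if $\langle D,N,r\rangle\in\ind(D)\cdot A$ for all $D$, $N$ and $r$ as above.
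\end{defn}

\subsection{The logarithm}\label{ssLog} By definition, $[\p^r]$ is the coefficient of $x^r$ in $(x/\exp(x))^{r+1}$. Lagrange inversion turns this into Mishchenko's formula
\begin{equation}\label{eqMish}
\log(y)=\sum_{r\geq 0}\la_r y^{r+1},\qquad \la_r=\frac{[\p^r]}{r+1}.
\end{equation}
Define
$$
M=\sum_{r\geq 0}\la_r\LL\subset\Z[\mathbf{b}].
$$
Products of submodules are taken in $\LL\otimes\Q$, and $M^0=\LL$. Since $\Z[\mathbf{b}]=\Z[\la_1,\la_2,\dots]$, the union of the chain $\LL\subset M\subset M^2\subset\cdots$ is $\Z[\mathbf{b}]$.

Fix a prime $\ell$. For $s\geq 0$ put
$$
l_s=\la_{\ell^s-1}=\ell^{-s}[\p^{\ell^s-1}],\qquad M_s=\sum_{i=0}^s l_i\,\LL_{(\ell)}.
$$
By Cartier's theorem \cite[A2.1.18]{Rav}, the series $\sum_s l_sy^{\ell^s}$ is the logarithm of a formal group law over $\LL_{(\ell)}$, and there is $\theta(y)\in y\,\LL_{(\ell)}[[y]]$ with $\log(y)=\sum_s l_s\theta(y)^{\ell^s}$. Hazewinkel's relations \cite[A2.2]{Rav} say that $\ell\, l_s=\sum_{i<s}l_iv_{s-i}^{\ell^i}$ for $s\geq 1$, with certain $v_1,v_2,\ldots\in\LL_{(\ell)}$. Therefore
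\begin{equation}\label{eqMs}
M_{(\ell)}=\bigcup_{s\geq 0}M_s,\qquad \ell\, l_s\in M_{s-1}\ \ (s\geq 1),\qquad \ell^sM_s\subset\LL_{(\ell)}.
\end{equation}

\section{Models over discrete valuation rings}

\subsection{Good models} Let $X$ be a variety over a complete discretely valued field $K$.

\begin{defn}
A \textit{good model} of $X$ is a regular, proper and flat $\cO$-scheme $\cX$ with generic fibre $X$, such that every irreducible component of the special fibre, with its reduced structure, is smooth and projective over $k$.
\end{defn}

We write the special fibre of a good model as a divisor $\sum_i e_iD_i$, and put $N_i=\cO_{\cX}(D_i)|_{D_i}$. By a theorem of Gabber, Liu and Lorenzini \cite[Thm. 8.2]{GLL},
\begin{equation}\label{eqGLL}
\ind(X)=\gcd_i\bigl(e_i\cdot\ind(D_i)\bigr),
\end{equation}
where the index of $D_i$ is taken over $k$.

\subsection{Resolution theorems}\label{ssRes} If $\dim X\leq 2$, then $X$ has a good model. Indeed, a regular proper model exists by \cite{CP}, and the embedded resolution of \cite{CJS} makes its reduced special fibre a strict normal crossings divisor. The components are then smooth and proper of dimension at most $2$, hence projective.

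In general we use a theorem of Gabber \cite[Thm. 2.4]{IT}, applied to a projective model of $X$. It produces a regular projective scheme whose reduced special fibre has normal crossings, and blowing up the strata makes the crossings strict. This gives the following statement.

\begin{thm}\label{thmGabber}
Let $X$ be a connected variety over $K$, and let $\ell$ be a prime invertible in $k$. There is a surjective generically finite morphism $X'\to X$ of degree prime to $\ell$, where $X'$ is a connected variety over $K$ having a good model.
\end{thm}

To compare $[X']$ with $[X]$ we use the generalized degree formula of Levine and Morel \cite[Thm. 4.4.7]{LM}.

\begin{thm}\label{thmLM}
Let $X'\to X$ be a surjective generically finite morphism of degree $d$ between connected varieties over a field of characteristic $0$. Then
$$
[X']-d[X]=\sum_\alpha\omega_\alpha[Z_\alpha]
$$
for some $\omega_\alpha\in\LL$ and some varieties $Z_\alpha$ of dimension less than $\dim X$ which admit morphisms to $X$.
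\end{thm}

\section{Main results}

\begin{prop}\label{propDeg}
Let $X$ be a variety of dimension $n$ over a complete discretely valued field $K$, and let $\cX$ be a good model of $X$. Then
$$
[X]=\sum_i e_i\sum_{r=0}^n\la_r\,\langle D_i,N_i,r\rangle .
$$
\end{prop}

\begin{proof}
Since $\cX$ and $\cO$ are regular, $\cX\to\Spec(\cO)$ is a local complete intersection morphism, and its cotangent complex has a class in the Grothendieck group of vector bundles on $\cX$. Let $\tau$ be the dual of this class. Its restriction to $X$ is $T_X$. Specialization of cycles is compatible with Chern classes and with degrees \cite[\S 20.3]{Ful}, so
\begin{equation}\label{eqSp}
[X]=\sum_i e_i\deg_k P(-\tau|_{D_i}).
\end{equation}

Fix $i$ and drop it from the notation. We compute the virtual tangent bundle of $D$ over $\cO$ from the two factorizations
$$
D\to\cX\to\Spec(\cO),\qquad D\to\Spec(k)\to\Spec(\cO).
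$$
The first gives $\tau|_D-N$. The second gives $T_D-\cO_D$, because $\Spec(k)$ is a principal divisor in $\Spec(\cO)$. Hence $\tau|_D=T_D+N-\cO_D$. Put $x=c_1(N)$ and $y=\exp(x)$. By (\ref{eqMish}),
$$
P(-\tau|_D)=\frac{x}{\exp(x)}\,P(-T_D)=\frac{\log(y)}{y}\,P(-T_D)=\sum_{r\geq 0}\la_r\,y^r P(-T_D).
$$
Taking degrees and substituting in (\ref{eqSp}) gives the formula.
\end{proof}

\begin{prop}\label{propType} Let $A$ be an $\LL$-submodule of $\LL\otimes\Q$.
\begin{enumerate}
\item An infinite field $F$ is of type $A$ if $[Z]\in\ind(Z)\cdot A$ for all varieties $Z$ over $F$.
\item Finite fields and the field $\C((t))$ are of type $\LL$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $N$ be a line bundle on a variety $D$ over $F$. Write $N=H_1\otimes H_2^{-1}$ with $H_1$, $H_2$ very ample, and put $y_j=\exp(c_1(H_j))$. Then
$$
\exp(c_1(N))=\exp(\log y_1-\log y_2)
$$
is the difference of $y_1$ and $y_2$ for the formal group law, so it is a power series in $y_1,y_2$ with coefficients in $\LL$. Thus $\langle D,N,r\rangle$ is an $\LL$-linear combination of the elements $\deg_F(y_1^ay_2^bP(-T_D))$. Such an element is zero if $a+b>\dim D$. Otherwise, Bertini's theorem provides a smooth complete intersection $Z\subset D$ of $a$ divisors in $|H_1|$ and $b$ divisors in $|H_2|$. Since $T_Z$ is the restriction of $T_D-aH_1-bH_2$, the element equals $[Z]$. As $\ind(D)$ divides $\ind(Z)$, this proves (1).

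By (1) and Theorem \ref{thmELW}, the field $\C((t))$ is of type $\LL$. By (1) and \S\ref{ssCob}, so is every algebraically closed field. Now let $F$ be finite. We may assume that $D$ is connected. Let $F'=H^0(D,\cO_D)$ and $f=[F':F]$. Then $\langle D,N,r\rangle$ is $f$ times the corresponding element for $D\otimes_{F'}\overline{F}$, so it lies in $f\LL$. Finally, $\ind(D)=f$ by the Lang--Weil estimates.
\end{proof}

Next we pass from the residue field to $K$. The use of alterations and induction on the dimension in part (2) follows the strategy of \cite{ELW}.

\begin{prop}\label{propUp}
Let $K$ be a complete discretely valued field whose residue field $k$ is of type $A$. Let $X$ be a variety over $K$.
\begin{enumerate}
\item If $X$ has a good model, then $[X]\in\ind(X)\cdot AM$.
\item If $\ell$ is a prime invertible in $k$, then $[X]\in\ind(X)\cdot (AM)_{(\ell)}$.
\end{enumerate}
In particular, if $k$ has characteristic $0$, then $K$ is of type $AM$.
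\end{prop}

\begin{proof}
By the hypothesis on $k$ and (\ref{eqGLL}), each $e_i\langle D_i,N_i,r\rangle$ lies in $\ind(X)\cdot A$. Since $\la_r\in M$, part (1) follows from Proposition \ref{propDeg}.

We prove (2) by induction on $\dim X$. We may assume that $X$ is connected. Choose $X'\to X$ as in Theorem \ref{thmGabber}, of degree $d$ prime to $\ell$. By Theorem \ref{thmLM},
$$
d[X]=[X']-\sum_\alpha\omega_\alpha[Z_\alpha],
$$
where the sum is empty if $\dim X=0$. The indices of $X'$ and of the $Z_\alpha$ are multiples of $\ind(X)$. Applying (1) to $X'$ and the induction hypothesis to the $Z_\alpha$, we see that the right-hand side lies in $\ind(X)\cdot(AM)_{(\ell)}$. This proves (2).

If $k$ has characteristic $0$, then (2) holds for all $\ell$, and the last assertion follows from Proposition \ref{propType}(1).
\end{proof}

It remains to decide which elements of $mM$ are cobordism classes.

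\begin{prop}\label{propAlg}
For every $m\geq 1$ and every prime $\ell$ we have $\LL_{(\ell)}\cap mM_{(\ell)}=(J_m)_{(\ell)}$. Hence $\LL\cap mM=J_m$.
\end{prop}

\begin{proof}
The generators of $J_m$ are the elements $m\la_{j-1}$ with $j\mid m$, so $J_m\subset\LL\cap mM$.

Conversely, let $a=\ord_\ell(m)$, and let $z\in M_{(\ell)}$ satisfy $\ell^az\in\LL_{(\ell)}$. By (\ref{eqMs}) there is a least $s$ with $z\in M_s$. Suppose $s>a$. Write $z=c\,l_s+z'$ with $c\in\LL_{(\ell)}$ and $z'\in M_{s-1}$. Both $\ell^{s-1}z$ and $\ell^{s-1}z'$ lie in $\LL_{(\ell)}$, so
$$
c\,[\p^{\ell^s-1}]=\ell^s(z-z')\in\ell\,\LL_{(\ell)}.
$$
The ring $\LL/\ell\LL$ is a domain. The image of $[\p^{\ell^s-1}]$ in it is non-zero, because its Todd genus is $1$. Hence $c\in\ell\,\LL_{(\ell)}$. But $\ell\,l_s\in M_{s-1}$, so $z\in M_{s-1}$, contrary to the choice of $s$.

Therefore $z\in M_a$. This means that $mz$ is an $\LL_{(\ell)}$-linear combination of the elements $(m/\ell^i)[\p^{\ell^i-1}]$, $0\leq i\leq a$, and these lie in $J_m$.
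\end{proof}

\begin{thm}\label{thmMain}
Let $K$ be a $p$-adic field, $m\geq 1$ and $n\geq 0$. Assume one of the following conditions:
\begin{enumerate}
\item $p\nmid m$;
\item $n\leq 2$;
\item $n\leq 2p-3$.
\end{enumerate}
Then the subgroup of $\LL_n$ generated by the classes of the $n$-dimensional varieties over $K$ with index divisible by $m$ is
$$
J_m\cap\LL_n=\sum_{j\mid m,\ j\leq n+1}\frac{m}{j}\,[\p^{j-1}]\cdot\LL_{n+1-j}.
$$
Without these conditions, a variety $X$ over $K$ with $m\mid\ind(X)$ satisfies $[X]\in J_m[1/p]$, and it satisfies $[X]\in J_m$ if it has a good model.
\end{thm}

\begin{proof}
Let $X$ be a variety of dimension $n$ with $m\mid\ind(X)$. The residue field of $K$ is of type $\LL$ by Proposition \ref{propType}. Propositions \ref{propUp} and \ref{propAlg} then show that $[X]\in(J_m)_{(\ell)}$ for all $\ell\neq p$, and that $[X]\in J_m$ if $X$ has a good model. This proves the last assertion.

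To get $[X]\in J_m$ in the three cases, it suffices to show that $[X]\in(J_m)_{(p)}$. In case (1) this is clear, since $m\in J_m$ is a unit in $\LL_{(p)}$. In case (2), $X$ has a good model by \S\ref{ssRes}. In case (3), consider a monomial of degree $n$ in $\la_1,\la_2,\dots$. Each of its factors $\la_r$ has $r+1\leq 2p-2$, so it lies in $\LL_{(p)}$ unless $r=p-1$. Moreover, $\la_{p-1}$ occurs at most once. Hence the degree $n$ part of $\Z[\mathbf{b}]$ is contained in $M_{(p)}$. Now (\ref{eqTriv}) gives $[X]\in mM_{(p)}$, and Proposition \ref{propAlg} applies.

Conversely, let $j\mid m$. Let $S$ be the Severi--Brauer variety of a central division algebra of degree $j$ over an extension $L/K$ of degree $m/j$. Every closed point of $S$ has degree divisible by $j$ over $L$, so by $m$ over $K$. For any variety $W$ over $K$, the $K$-variety $S\times_KW$ therefore has index divisible by $m$, and its class is $\frac mj[\p^{j-1}][W]$. Since the classes $[W]$ generate $\LL$, the theorem follows.
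\end{proof}

\begin{thm}\label{thmChi}
Let $X$ be a variety of dimension $n$ over a $p$-adic field. Let $m=\ind(X)$ if $n\leq\max(2,2p-3)$, and let $m$ be the prime-to-$p$ part of $\ind(X)$ otherwise. Then
$$
m\ \big|\ \lcm(1,2,\dots,n+1)\cdot\chi(X,E)
$$
for every coherent sheaf $E$ on $X$. In particular, if $X$ is geometrically rationally connected, then every prime power dividing $m$ is at most $n+1$.
\end{thm}

\begin{proof}
By induction on the dimension of the support, the Grothendieck group of coherent sheaves on $X$ is generated by the classes $Rf_\ast\cO_Z$, where $f:Z\to X$ runs over projective resolutions of the integral closed subschemes of $X$. So we may replace $\chi(X,E)$ by $\td[Z]$ for such a $Z$. Since $m\mid\ind(Z)$ and $\dim Z\leq n$, Theorem \ref{thmMain} shows that $\td[Z]$ is an integral linear combination of the numbers $m/j$ with $j\mid m$ and $j\leq n+1$. Each of them becomes a multiple of $m$ after multiplication by $\lcm(1,\dots,n+1)$. For the last assertion, note that $\chi(X,\cO_X)=1$.
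\end{proof}

The factor $\lcm(1,\dots,n+1)$ cannot be replaced by a proper divisor. Indeed, for a prime power $q\leq n+1$, let $S$ be the Severi--Brauer variety of a central division algebra of degree $q$ over $K$. Then $S\times\p^{n+1-q}$ is geometrically rational, of dimension $n$ and index $q$.

As an example, let $X$ be a smooth complete intersection of $n$ quadrics in $\p^{2n}$. Then $\chi(X,\cO_X)=1$ and $\ind(X)$ divides $2^n$, and (\ref{eqTodd}) gives nothing more. If $p$ is odd, Theorem \ref{thmChi} gives $\ind(X)\leq n+1$. For $n=2$ and any $p$ it gives $\ind(X)\leq 2$, which also follows from \cite{CV}.

\begin{rem}
For surfaces the answer is complete at all primes. The map $(\td,c_2):\LL_2\to\Z^2$ is an isomorphism. It sends $[\p^2]$ to $(1,3)$ and $[\p^1]^2$ to $(1,4)$. Hence $[X]\in J_m$ if and only if $m$ divides both $c_2(X)$ and $6\chi(X,\cO_X)$. So for every surface $X$ over a $p$-adic field,
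$$
\ind(X)\ \big|\ \gcd\bigl(c_2(X),\,6\chi(X,\cO_X)\bigr).
$$
The index of an Enriques surface thus divides $6$, and the index of a K3 surface divides $12$.

No proper divisor of $12$ works for all K3 surfaces. A double cover of a non-trivial Severi--Brauer surface, branched along a smooth member of the linear system of $\omega^{-2}$, is a K3 surface with index divisible by $3$. Next, suppose $\#k\equiv 1\pmod 4$. Let $\pi$ be a uniformizer, let $u$ be a unit whose reduction generates $k^\times$, and consider the quartic
$$
x_0^4-ux_1^4=\pi(x_2^4-ux_3^4).
$$
Let $L/K$ be a finite extension whose residue degree is not divisible by $4$. Then $u$ is not a fourth power in the residue field of $L$. So $x^4-uy^4$ has no non-trivial zero over $L$, and its non-zero values have valuation divisible by $4$. An $L$-point of the quartic therefore forces the ramification index to be divisible by $4$. Hence the quartic has index $4$. We do not know whether a single K3 surface over a $p$-adic field can have index $12$.
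\end{rem}

We end with an application to complex varieties. Let $G$ be a finite abelian $\ell$-group acting on a variety $X$ of dimension $n$ over $\C$, with $\ell\nmid\chi(X,\cO_X)$. The denominators of the Todd class show that there is an orbit of length at most $\ell^{\lfloor n/(\ell-1)\rfloor}$; cf.\ \cite{KZ}. For groups of fixed rank we obtain a bound which is polynomial in $n$. The cobordism classes of manifolds on which such a group acts without fixed points were determined by tom Dieck \cite{tD}. This corresponds to $m=\ell$ below.

\begin{thm}
Let $G$ be a finite abelian group generated by $d\geq 2$ elements, acting on a variety $X$ of dimension $n$ over $\C$.
\begin{enumerate}
\item If $m$ divides the length of every orbit in $X(\C)$, then $[X]\in mM^{d-1}$. For $d=2$ this says that $[X]\in J_m$.
\item If $G$ is an $\ell$-group and $\ell\nmid\chi(X,\cO_X)$, then there is an orbit of length at most $\bigl(1+\frac{n}{d-1}\bigr)^{d-1}$.
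\end{enumerate}
\end{thm}

\begin{proof}
Let $F=\C((t_1))\cdots((t_d))$. By Propositions \ref{propType} and \ref{propUp}, $F$ is of type $M^{d-1}$. Since $\Gal(\overline F/F)\cong\widehat{\Z}^d$, there is a continuous surjection $\rho:\Gal(\overline F/F)\to G$. The twist $X^\rho$ of $X_F$ by $\rho$ is a variety over $F$ with $[X^\rho]=[X]$. So for (1) it suffices to show that $m\mid\ind(X^\rho)$.

The rank $d$ valuation of $F$ is henselian with residue field $\C$, so it extends uniquely to $\overline F$. As $X$ is proper, we get a specialization map $X(\overline F)\to X(\C)$. It commutes with $G$ and is constant on Galois orbits. A point of $X^\rho$ over a finite extension $L$ is a point $z\in X(\overline F)$ with $\sigma(z)=\rho(\sigma)^{-1}z$ for all $\sigma\in\Gal(\overline F/L)$. Its specialization is fixed by $H=\rho(\Gal(\overline F/L))$. Hence $m$ divides $[G:H]$, which divides $[L:F]$. This proves (1).

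For (2), let $m$ be the least length of an orbit. It is a power of $\ell$ and divides all the other lengths. By (1), $\chi(X,\cO_X)$ is an integral linear combination of the numbers
$$
\td(m\,\la_{r_1}\cdots\la_{r_{d-1}})=\frac{m}{(r_1+1)\cdots(r_{d-1}+1)},\qquad r_1+\dots+r_{d-1}\leq n .
$$
One of them must have non-positive $\ell$-adic valuation. For this one $m\leq\prod_i(r_i+1)$, and the inequality of arithmetic and geometric means gives the bound.
\end{proof}

For $d=2$ the bound in (2) is $n+1$. It is attained when $n+1$ is a power of $\ell$, by the Heisenberg action of $(\Z/(n+1)\Z)^2$ on $\p^n$.

\end{document}
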